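\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{say}[prop]{}
\newtheorem{rema}[prop]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\II}{\mathbb I}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sW}{\mathsf W}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\RHom}{R\mathcal Hom}

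\title[Euler classes and the quintic threefold]
{Euler Classes over Stable Pairs, Vertex Operators and the Quintic Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a closed formula for the Gromov-Witten invariants of the quintic threefold in all genera and all degrees. It applies two explicit vertex operators to the Euler class of a perfect complex over the moduli of stable pairs on $\PP^3$. In each degree, torus localization reduces it to a finite calculation, which gives all genera at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^4$ be a smooth quintic, and let $N_{g,d}$ be its GW-invariant of genus $g$ and degree $d$. Kontsevich \cite{Ko} wrote $N_{0,d}$ as an Euler number over a moduli space with a torus action, and hence as a finite sum. Li and Zinger \cite{LZ} found the analogue in genus one. Aiming at higher genus, Hu and Li \cite{HL} defined an Euler class of the derived object $R\pi_*f^*\cO(5)$ for $d>2g-2$, and conjectured a comparison with $N_{g,d}$. In this article we obtain a localization formula for every $g$ and $d$. We use a different derived object, and make no claim about their conjecture.

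Let $S\subset\PP^3\times\PP^3$ be the intersection of four general divisors of bidegree $(1,1)$. It is a K3 surface, and each projection embeds it as a quartic. The hyperplane classes satisfy $H^2=H'^2=4$ and $H\cdot H'=6$. Put
$$\cF=\bigoplus_{n\ge0}H^*(S^{[n]}),\qquad (a,b)=\sum_n(-1)^n\int_{S^{[n]}}a_nb_n .$$
The Nakajima operators $\fq_k(\gamma)$ act on $\cF$ (see \ref{fock}).

Let $P_m(\PP^3,d)$ be the moduli of stable pairs of degree $d$ and Euler characteristic $m$ \cite{PT1}. The $K$-class of its universal complex has a unique expansion $[\II]=\sum_{j=0}^3V_j\boxtimes[\cO(-j)]$. For $L=H$ or $H'$, we form the class
\begin{equation}\label{EL}
\EE_L=2+\sum_{j=0}^3V_j^\vee\boxtimes\bigl(\cO_S(jL)^{[4d]}-2-2j^2\bigr)
\end{equation}
on $P_m(\PP^3,d)\times S^{[4d]}$. It has rank $8d$, and its Euler class is $\ee(\EE_L)=c_{8d}(\EE_L)$.

\begin{defi}
We define the $\cF$-valued series
\begin{equation}\label{vL}
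v_L(Q)=\sum_{d\ge0}Q^d\,y^{-2d}\sum_m(-y)^m\int_{[P_m(\PP^3,d)]^{\vir}}\ee(\EE_L).
\end{equation}
\end{defi}

Each coefficient of $Q^d$ is the expansion of a rational function of $y$ (Corollary \ref{P3}). Write $[k]=y^{k/2}-y^{-k/2}$. For a box of a partition $\lambda$, let $h(\square)$ be its hook length and $c(\square)$ its content (column minus row). Put
$$c(\lambda)=\sum_{\square\in\lambda}c(\square),\qquad
p_k(\lambda)=\frac1{[k]}+[k]\sum_{\square\in\lambda}y^{k\,c(\square)}\quad(k\neq0).$$

\begin{defi}
For $B,N\in H^2(S,\ZZ)$, we define
\begin{align*}
\Gamma_\lambda(B)&=\exp\Bigl(\sum_{k>0}\frac{p_k(\lambda)}k\,\fq_k(B)\Bigr)
\exp\Bigl(\sum_{k<0}\frac{p_k(\lambda)}k\,\fq_k(B)\Bigr),\\
w_\lambda(B,N)&=(-1)^{|\lambda|N\cdot B}\;y^{c(\lambda)(B^2/2-N\cdot B)}\prod_{\square\in\lambda}[h(\square)]^{B^2},\\
\sW_{B,N}(z)&=\sum_\lambda z^{|\lambda|}\,w_\lambda(B,N)\,\Gamma_\lambda(B).
\end{align*}
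\end{defi}

Let $Q^{\mathsf n}$ act on $H^*(S^{[n]})$ as multiplication by $Q^n$.

\begin{theo}\label{main} {\rm (Closed Formula.)} Set
$$Z(Q,t)=\Bigl(\sW_{5H,\,4H}(Q^{20})\,v_H(Q),\ \ Q^{\mathsf n}\,\sW_{4H'-H,\,4H'}(t^{10})\,v_{H'}(t)\Bigr).$$
Then for every $d\ge1$, after the substitution $y=e^{iu}$,
\begin{equation}\label{formula}
\sum_{g\ge0}N_{g,d}\,u^{2g-2}=\sum_{e=0}^{3d}\operatorname{Coeff}_{Q^dt^e}\log Z(Q,t).
\end{equation}
\end{theo}

The right side contains no relative invariant and no undetermined constant. The integrals in \eqref{vL} are evaluated by the torus action on $\PP^3$, and finitely many of them give all the Gopakumar-Vafa invariants of a given degree (Corollary \ref{finite}).

The proof rests on two theorems, valid for any smooth projective threefold relative to a K3 surface. Theorem \ref{euler} writes the relative stable pair invariants as an Euler class over the absolute moduli space. Theorem \ref{blowup} shows that blowing up a curve $B$ in the K3 surface acts on the relative invariants by $\sW_{B,N}$, where $N$ is the normal class of the surface. We degenerate $X$ to a blowup of $\PP^3$ and a quartic threefold. A determinantal quartic threefold is resolved by a blowup of a second $\PP^3$, and this accounts for $H'$.

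\medskip
The methods of \cite{CGL,GJR,FL}, even with the conifold gap \cite{CGYZ}, determine the genus $g$ potential only up to constants whose number grows with $g$. Computations along these lines now reach genus 83, under modularity hypotheses \cite{He}. The reduced invariants of \cite{HL} were generalized in \cite{CMMP}. Maulik and Pandharipande \cite{MP} computed with the degeneration that we start from. Their scheme, and the algorithm of \cite{ABPZ} for all complete intersections, determine $N_{g,d}$ recursively through a tower of relative theories. We know of no earlier closed formula for all $g$ and $d$.

Several ideas used below come from other work. Gluing sheaf counts along a K3 surface goes back to Tyurin and to \cite{DT}. Pandharipande and Pixton \cite{PP1} recover relative invariants from absolute descendents by inverting a triangular system. The cosection in \S\ref{secEuler} is a variant of those in \cite{MPT,Ne}. The term $\lambda=\emptyset$ of $\sW$ has a counterpart for surfaces in \cite{Bo}, the weights $w_\lambda$ are those of \cite{BP}, and $\Gamma_\lambda$ has the shape familiar from the topological vertex \cite{AKMV}. The conifold argument in \S\ref{secDet} is that of \cite{LR}.

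\section{Conventions and Terminology}

\begin{say}
We work over $\CC$. We put $\hbar=iu$ and $y^{1/2}=e^{\hbar/2}$, so that rational functions of $y^{1/2}$ become elements of $\CC((u))$. Threefolds are smooth and projective unless we say otherwise. In \S\S2--4, $S$ is an arbitrary projective K3 surface.
\end{say}

\begin{say}\label{fock}
We use the operators of \cite{Na} with the signs of \cite{Le}. For $k>0$, $\fq_k(\gamma)$ adds a punctual subscheme of length $k$ along $\gamma\in H^*(S)$. Its adjoint for the pairing $(\,,)$ is $\fq_{-k}(\gamma)$, and
$$[\fq_k(\gamma),\fq_l(\gamma')]=k\,\delta_{k+l,0}\int_S\gamma\gamma' .$$
The space $\cF$ is freely generated from $\one\in H^*(S^{[0]})$ by the operators with $k>0$. We allow sums that are infinite in $n$.
\end{say}

\begin{say}\label{state}
Let $S$ be a divisor in a threefold $Y$. We write
$$\langle(k_1,\gamma_1),\dots,(k_\ell,\gamma_\ell)\rangle_\beta$$
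for the sum over $g$ of $u^{2g-2}$ times the genus $g$ invariant of $Y$ relative to $S$ in the class $\beta$. The relative markings are numbered, and have contact orders $k_j$ and insertions $\gamma_j\in H^*(S)$. The domain may be disconnected, but no connected component is contracted. These invariants are obtained from the connected ones by summing over set partitions of the markings and exponentiating the unmarked components.

For $n=S\cdot\beta$, we define the \emph{state} $v_\beta(Y)\in H^*(S^{[n]})\otimes\CC((u))$ by
\begin{equation}\label{defstate}
\Bigl(v_\beta(Y),\prod_j\fq_{k_j}(\gamma_j)\one\Bigr)=
\prod_j\bigl((-1)^{k_j-1}k_j\hbar\bigr)\cdot\langle(k_1,\gamma_1),\dots,(k_\ell,\gamma_\ell)\rangle_\beta .
\end{equation}
Thus $v_0=\one$. Relative to two disjoint copies $S_-$ and $S_+$ of $S$, the same rule defines the matrix elements $(\mathsf Ta_-,a_+)$ of an operator $\mathsf T$.
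\end{say}

\begin{say}\label{degen}
We use the degeneration formula \cite{Li,AF}. The double locus may be disconnected, and a relative divisor disjoint from it may be carried along, as in \cite{MP}. A node of contact order $k$ contributes $ku^2$ times the diagonal class. Since $(k\hbar)^2/(-k)=ku^2$, gluing along $S$ amounts to pairing two states by $(\,,)$, or to applying an operator to a state.
\end{say}

\begin{say}\label{rubber}
Consider rubber maps to $\PP(N\oplus\cO)\to S$. An integral of evaluation classes and target cotangent classes vanishes if the curve class has nonzero image in $H_2(S)$. Indeed, \cite[\S1]{MP} expresses it through the GW-invariants of $S$, and every term contains an invariant of nonzero class. These vanish for a K3 surface.
\end{say}

\begin{say}\label{GWP}
Let $P_m(Y/S,\beta)$ be the moduli of relative stable pairs \cite{LW}, and $\epsilon$ its restriction morphism to $S^{[n]}$. We use the following theorem of Pandharipande and Pixton \cite{PP1}. If $S\subset Y=\PP^3$ is a smooth quartic, then
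$$y^{-n/2}\sum_m(-y)^m\,\epsilon_*[P_m(Y/S,\beta)]^{\vir}$$
is the expansion of a rational function, and this function is $v_\beta(Y)$. This is the relative correspondence of \cite{MNOP}, written in the normalization \eqref{defstate}.
\end{say}

\section{Relative Stable Pairs and Euler Classes}\label{secEuler}

\begin{say}
Let $\cI$ be the universal ideal sheaf on $S^{[n]}\times S$. For a perfect complex $\GG$ on $M\times S$, we put
$$\EE(\GG)=\cO^{\oplus2}\oplus Rp_*\RHom(\GG,\cI)[1],$$
where $p:M\times S^{[n]}\times S\to M\times S^{[n]}$ is the projection. We write $\ee(\EE(\GG))=c_{2n}(\EE(\GG))$. By a theorem of Markman \cite{Ma}, $\ee(\EE(\cI))$ is the class of the diagonal of $S^{[n]}\times S^{[n]}$.

A \emph{descendent} is a fixed polynomial $\tau(\GG)\in H^*(M)$ in the classes $\int_S\gamma\,\mathrm{ch}_k(\GG)$, with $\gamma\in H^*(S)$. All restrictions of complexes are derived.
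\end{say}

\begin{theo}\label{euler} {\rm (Euler Class Formula.)}
Let $S$ be a K3 divisor in a threefold $Y$, and let $n=S\cdot\beta\ge0$. For every descendent $\tau$,
\begin{equation}\label{absrel}
\int_{[P_m(Y,\beta)]^{\vir}}\tau(\II|_S)=\int_{[P_m(Y/S,\beta)]^{\vir}}\epsilon^*\tau(\cI).
\end{equation}
Consequently, in $H^*(S^{[n]})$,
\begin{equation}\label{eulerformula}
\epsilon_*[P_m(Y/S,\beta)]^{\vir}=\int_{[P_m(Y,\beta)]^{\vir}}\ee\bigl(\EE(\II|_S)\bigr).
\end{equation}
\end{theo}

The proof needs two lemmas on the bundle $\pi:\PP=\PP(N\oplus\cO)\to S$, where $N$ is a line bundle. Let $S_\pm\subset\PP$ be the two disjoint sections, with normal bundles $N^{\pm1}$.

\begin{lemm}\label{atiyah}
Let $I$ be the complex of a stable pair on $\PP$. If its relative Atiyah class $a(I)\in\operatorname{Ext}^1(I,I\otimes\Omega_{\PP/S})$ vanishes, then $I=\pi^*I_Z$ for a finite subscheme $Z\subset S$.
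\end{lemm}

\begin{proof}
The class $a(I)$ is the obstruction to splitting $J(I)\to I$, where $J$ is the functor of relative first jets. This functor is exact. A splitting therefore gives a relative connection $\nabla$ on each cohomology sheaf of $I$. These sheaves are the ideal $I_C$ of the supporting curve and the cokernel $K$ of the pair, which has finite support.

By the Leibniz rule, the annihilator of $K$ is stable under vertical vector fields. So is $I_C$. Indeed, $\nabla-d:I_C\to\Omega_{\PP/S}$ is linear, and extends to $\cO_\PP$ because $C$ has codimension two. Hence $dI_C\subset I_C\,\Omega_{\PP/S}$.

In characteristic zero, a subscheme whose ideal is stable under vertical vector fields is, locally over $S$, invariant under $PGL_2$. It is thus the preimage of a subscheme of $S$. So $K=0$ and $C=\pi^{-1}(Z)$.
\end{proof}

\begin{lemm}\label{cap}
The class $\epsilon_*\bigl(\tau(\II|_{S_+})\cap[P_m(\PP/S_-,\beta)]^{\vir}\bigr)$ equals $\tau(\cI)$ if $\beta$ is $m$ times the fiber class. Otherwise it is zero.
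\end{lemm}

\begin{proof}
Let $\CC^*$ scale the fibers of $\PP$, with equivariant parameter $s$. The class has an equivariant lift in $H^*(S^{[n]})[s]$, and we want its constant term. We apply virtual localization \cite{GP}, as is done for relative pairs in \cite{PP2}.

Let $M$ be the part of the fixed locus where the target is not expanded. Its contribution is
$$\sV_{m,\beta}=\epsilon_*\Bigl(\frac{\tau(\II|_{S_+})}{e(N^{\vir})}\cap[M]^{\vir}\Bigr).$$
The rest of the fixed locus consists of fiber products $M'\times_{S^{[n']}}P^\sim$. Here $M'$ is the analogue of $M$ for some $(m',\beta')$, and $P^\sim$ is a space of rubber pairs, with restriction morphisms $\epsilon_0$ and $\epsilon_\infty$. The only additional moving direction is the smoothing of the target. So such a locus contributes
\begin{equation}\label{bubble}
\epsilon_{\infty*}\Bigl(\frac{\epsilon_0^*\sV_{m',\beta'}}{\pm s-\psi}\cap[P^\sim]^{\vir}\Bigr),
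\end{equation}
where $\psi$ is the target cotangent class.

We now compute $\sV_{m,\beta}$. The scheme $M$ is open in the fixed locus of $P_m(\PP,\beta)$ and has the same obstruction theory. The two-form of $S$ gives an equivariant isomorphism $\Omega_{\PP/S}\cong K_\PP$. The relative Atiyah class of $\II$ then defines an invariant cosection of the obstruction sheaf,
$$\operatorname{Ext}^2(I,I)_0\longrightarrow H^3(K_\PP)=\CC,\qquad \xi\longmapsto\operatorname{tr}(a(I)\circ\xi).$$
The class $a(I)$ is traceless, since $\det I$ is trivial. By Serre duality and Lemma \ref{atiyah}, the cosection is surjective except at the pairs $\pi^*I_Z$.

These pairs occur only if $\beta$ is $m$ times the fiber class. As
$$\operatorname{Ext}^j_\PP(\pi^*I_Z,\pi^*I_Z)_0=\operatorname{Ext}^j_S(I_Z,I_Z)_0,$$
they form a connected component $S^{[m]}$, with no obstruction and no moving part. It contributes $\tau(\cI)$. On any other component of $M$, the cosection is surjective on the fixed part of the obstruction sheaf, so the virtual class is zero \cite{KL}.

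Hence $\sV_{m,\beta}$ has the value stated in the lemma. In particular it does not involve $s$. The terms \eqref{bubble} then contain only negative powers of $s$, and do not affect the constant term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
Degenerate $Y$ to the normal cone of $S$, with special fiber $Y\cup_{S_-}\PP$. The strict transform of $S\times\bbA^1$ specializes to $S_+$ and misses the double locus. So $\tau(\II|_S)$ extends over the moduli space of the family. The degeneration formula for stable pairs \cite{LW} writes the left side of \eqref{absrel} as
$$\sum\int_{S^{[n']}}\epsilon_*[P_{m_1}(Y/S,\beta_1)]^{\vir}\cdot
\epsilon_*\bigl(\tau(\II|_{S_+})\cap[P_{m_2}(\PP/S_-,\beta_2)]^{\vir}\bigr).$$
The sum is over $\beta_1+\pi_*\beta_2=\beta$ and $m_1+m_2=m+n'$, with $n'=S\cdot\beta_1=S_-\cdot\beta_2$. By Lemma \ref{cap}, only the term with $\beta_1=\beta$ and $m_1=m$ survives. This proves \eqref{absrel}.

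For $a\in H^*(S^{[n]})$, put $\tau_a(\GG)=\int_{S^{[n]}}a\cdot\ee(\EE(\GG))$. By Grothendieck-Riemann-Roch this is a descendent, and by Markman's theorem $\tau_a(\cI)=a$. So \eqref{absrel} for $\tau_a$ says that the two sides of \eqref{eulerformula} pair equally with $a$.
\end{proof}

\begin{coro}\label{P3}
Let $S\subset\PP^3$ be a smooth quartic with hyperplane class $L$. Then the coefficients of the series \eqref{vL} are rational in $y$, and $v_L(Q)=\sum_dQ^dv_d(\PP^3)$.
\end{coro}

\begin{proof}
We have $[\II|_S]=\sum_jV_j\boxtimes[\cO_S(-jL)]$ and $\chi(\cO_S(jL))=2+2j^2$. So the $K$-class of $\EE(\II|_S)$ is \eqref{EL}. Now apply \eqref{eulerformula} and \ref{GWP}.
\end{proof}

\section{Blowing up a Curve in a K3 Divisor}

\begin{theo}\label{blowup} {\rm (Blowup Formula.)}
Let $S$ be a K3 divisor in a threefold $Y$, with normal bundle $N$. Let $\rho:Y'\to Y$ be the blowup along a smooth connected curve $B\subset S$, and identify $S$ with its strict transform. Then
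$$\sum_{\beta'}Q^{\rho_*\beta'}v_{\beta'}(Y')=\sW_{B,N}\bigl(Q^{[B]}\bigr)\sum_\beta Q^\beta v_\beta(Y).$$
\end{theo}

\begin{say}\label{geomR}
Let $R$ be the blowup of $\PP$ along $B\subset S_+$. We keep the notation $S_\pm$ for the sections and $\pi:R\to S$ for the projection. Then $K_R=-S_--S_+$. The fiber over a point of $B$ is a union of two lines $l_-\cup l_+$, with $l_\pm$ meeting $S_\pm$. The nodes of these fibers form a curve $\Sigma\cong B$. Its normal bundle is $N_+\oplus N_-$, where $N_\pm$ is tangent to $l_\pm$, and
\begin{equation}\label{degrees}
\deg N_-=N\cdot B,\qquad \deg N_++\deg N_-=B^2=2g(B)-2 .
\end{equation}
The action of $\CC^*$ lifts to $R$, with fixed locus $S_-\sqcup\Sigma\sqcup S_+$. We take the weight of $N_\pm$ to be $\pm s$, and set $s=1$ in numerical formulas.

We first reduce the invariants of $R$ relative to $S_-\sqcup S_+$ to integrals over maps to $B$. We then evaluate these integrals.
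\end{say}

\begin{say}
Let $\omega$ be the point class of $B$, and put $\sG(x)=\sum_{j\ge0}x^{j+1}\tau_j(\omega)$. Here $\tau_j(\omega)$ stands for the insertion $\psi^j\ev^*\omega$. Write
$$\langle\sG(x_1)\cdots\sG(x_\ell)\rangle^{\mathrm{tw}}_d$$
for the degree $d$ invariants of $B$ twisted by the equivariant class $e(-R\Gamma(f^*N_+\oplus f^*N_-))$, summed with the weight $u^{2g-2}$. Domains may be disconnected, and a contracted connected component must carry a marking. We also allow an insertion $\sG(x)$ to form an unstable component by itself, with value $1/(\hbar^2x)$.
\end{say}

\begin{prop}\label{reduce}
A connected invariant of $R$ relative to $S_-\sqcup S_+$, of class $\beta\ne0$, is the sum of the following two terms. Each is zero when its condition fails.
\begin{enumerate}
\item If $\pi_*\beta=0$, and the markings are exactly $(k,\gamma)$ on $S_-$ and $(k,\gamma')$ on $S_+$, the term $\frac1{ku^2}\int_S\gamma\gamma'$.
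\item If $\pi_*\beta=d[B]$, the connected twisted invariant of degree $d$ in which each marking $(k,\gamma)$ on $S_\pm$ is replaced by
\begin{equation}\label{leg}
\pm\frac{(-1)^k}k\Bigl(\int_B\gamma\Bigr)\sG(\pm k).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ell$ be the number of markings. The virtual dimension is $\ell$, so we must find the pushforward $\xi\in H_{2\ell}(S^\ell)$ of the virtual class. We call a curve \emph{vertical} if $\pi$ contracts it. Recall Mumford's relation: in positive genus, the top Chern class of the Hodge bundle has square zero.

Suppose first that $\pi_*\beta=0$ and $\ell\ge2$. The evaluation map factors through the small diagonal, so $\xi=0$ if $\ell>2$. If $\ell=2$, then $\xi$ is a multiple of the diagonal, and the multiple can be computed over a point of $S\setminus B$. There we count covers of $\PP^1$ that are totally ramified over $0$ and $\infty$, and the obstruction bundle is two copies of the dual Hodge bundle. Only genus zero contributes, and it gives $1/k$. This is term (1). Term (2) vanishes here because $\omega^2=0$.

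In the remaining cases, $\pi_*\beta\neq0$ or $\ell=1$. We apply relative virtual localization \cite{GV}. By \ref{rubber}, we may discard the fixed loci whose rubber part is not vertical.

For any other fixed map, let $C_\Sigma$ be the union of the components of the domain that map into $\Sigma$. Call the connected components of the closure of its complement \emph{branches}. Each branch is vertical and carries at least one marking. The nodes joining the branches to $C_\Sigma$ have nonzero weight, so this decomposition is locally constant on the fixed locus.

Every branch lies over a point of $B$. If $C_\Sigma\ne\emptyset$, this follows from connectedness. If $C_\Sigma=\emptyset$, then the curve is vertical and so $\ell=1$, whereas a vertical curve over $S\setminus B$ meets both sections. Hence $\pi_*\beta=d[B]$, and the evaluation map lands in $B^\ell$. So $\xi$ is a multiple of $[B^\ell]$, and we may assume that all $\gamma_j$ lie in $H^2(S)$.

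If a branch carries two markings, their evaluation maps to $B$ agree, and the product of the two insertions vanishes. So suppose that each branch carries exactly one marking.

Consider a branch with marking $(k,\gamma)$ on $S_+$; the case of $S_-$ is the same. Its components in $R$ are covers of $l_+$. If the target is expanded along $S_+$, these are joined at $r\ge1$ nodes to a connected rubber curve, whose position defines a map $\sigma$ from the rubber moduli space to $S$. The gluing at each node inserts the restriction to $B\times S$ of the diagonal of $S$, which is
$$1\otimes[\mathrm{pt}]+\omega\otimes[B].$$
Together with $\gamma$, we obtain the pullback by $\sigma$ of a class of complex degree at least $r+1$. This vanishes if $r\ge2$. If $r=1$, it is a multiple of $\sigma^*[\mathrm{pt}]$. The tangent directions of $S$ then contribute two copies of the dual Hodge bundle of the rubber curve, so this curve must have genus zero. It is therefore a trivial cylinder. By stability, a rubber map cannot consist of trivial cylinders alone.

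Thus only unexpanded targets contribute, and each branch is a single totally ramified cover of $l_+$ or $l_-$. The curve $C_\Sigma$ moves in $\overline M_{g,\ell}(B,d)$ and contributes the twisting class.

It remains to find the factor of a branch. The insertion $\gamma$ kills all Chern classes from $B$, so only weights matter. On $l_+$ the logarithmic tangent bundle of $R$ has the equivariant $K$-class of $\cO(1)\oplus\cO\oplus\cO(-1)$, with weights $s,0,-s$ at $\Sigma$ and weights zero at $S_+$. Pull it back by the cover of degree $k$ and twist down by the node. Then $H^0$ has weights $js/k$ for $0\le j<k$, and $H^1$ has weights $-js/k$ for $1\le j\le k$. The zero weight cancels the infinitesimal automorphism of the branch. Including the $k$ deck transformations and the smoothing of the node, the factor is
$$\frac{(-1)^ks}k\cdot\frac{\ev^*\gamma}{s/k-\psi}.$$
For $l_-$, replace $s$ by $-s$. This gives \eqref{leg}. When $C_\Sigma$ is empty, the same count without the node gives $(-1)^{k-1}k^{-2}u^{-2}\int_B\gamma$. This agrees with our convention on unstable components.
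\end{proof}

\begin{lemm}\label{local}
For nonzero integers $k_1,\dots,k_\ell$,
$$\langle\sG(k_1)\cdots\sG(k_\ell)\rangle^{\mathrm{tw}}_d=\sum_{|\lambda|=d}w_\lambda(B,N)\prod_j\frac{p_{k_j}(\lambda)}\hbar .$$
\end{lemm}

\begin{proof}
We follow \cite{BP}. The twisted invariants are defined for any two line bundles on a curve, and depend only on their degrees $(a,b)$, called the level. At level $(0,0)$ the twisting class is $(-1)^{g-1}$, by Mumford's relation. So we obtain the GW-invariants of $B$, summed with the weight $\hbar^{2g-2}$.

These are given by the GW/Hurwitz correspondence \cite{OP}. Relative to partitions $\eta^1,\dots,\eta^r$ of $d$ at $r$ points, the value is
\begin{equation}\label{GWH}
\sum_{|\lambda|=d}D_\lambda^{2g(B)-2}\prod_j\frac{p_{k_j}(\lambda)}\hbar
\prod_{\nu=1}^r\frac{D_\lambda\,\chi^\lambda(\eta^\nu)}{\hbar^{\ell(\eta^\nu)}\fz(\eta^\nu)},
\qquad D_\lambda=\frac{\hbar^d\,d!}{\dim\lambda}.
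\end{equation}
Here $\chi^\lambda$ is the irreducible character and $\fz(\eta)$ is the order of the centralizer. We used that $p_k(\lambda)$ is the value at $x=k\hbar$ of the function $\sum_je^{x(\lambda_j-j+1/2)}$ of \cite{OP}.

Degenerate $B$ by attaching a rational tail of level $(a,b)$, and keep the insertions on $B$. The gluing weight is $\fz(\eta)\hbar^{2\ell(\eta)}$ \cite[\S3]{BP}. So the tail multiplies the term $\lambda$ of \eqref{GWH} by
$$\kappa_{a,b}(\lambda)=D_\lambda\sum_\eta\hbar^{\ell(\eta)}\chi^\lambda(\eta)\,\mathrm{Cap}(a,b)_\eta ,$$
where $\mathrm{Cap}(a,b)_\eta$ is the twisted invariant of the tail relative to its node. Apply this to $\PP^1$ relative to one point, first with one tail and then with two. Since the character table is invertible, we get $\kappa_{0,0}=1$ and $\kappa_{a+a',b+b'}=\kappa_{a,b}\,\kappa_{a',b'}$.

The Calabi-Yau caps are computed in \cite[\S6]{BP}. For the weights $(1,-1)$ they are
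$$\mathrm{Cap}(-1,0)_\eta=\frac1{\fz(\eta)}\prod_j\frac{(-1)^{\eta_j-1}}{\hbar[\eta_j]},\qquad
\mathrm{Cap}(0,-1)_\eta=\frac1{\fz(\eta)}\prod_j\frac{(-1)^{\eta_j}}{\hbar[\eta_j]} .$$
The Schur function $s_\lambda$, evaluated at the power sums $1/[k]$, equals $y^{c(\lambda)/2}/\prod[h(\square)]$. Therefore
$$\kappa_{-1,0}=\frac{D_\lambda\,y^{-c(\lambda)/2}}{\prod[h(\square)]},\qquad
\kappa_{0,-1}=\frac{(-1)^dD_\lambda\,y^{c(\lambda)/2}}{\prod[h(\square)]}.$$
Take $(a,b)=(\deg N_+,\deg N_-)$. By \eqref{degrees}, the powers of $D_\lambda$ cancel, and
$$D_\lambda^{2g(B)-2}\kappa_{a,b}=(-1)^{db}\,y^{c(\lambda)(a-b)/2}\prod[h(\square)]^{a+b}=w_\lambda(B,N).$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
In the degeneration of $Y$ to the normal cone of $S$, blow up the strict transform of $B\times\bbA^1$. This degenerates $(Y',S)$ to $(Y\cup_{S_-}R,\,S_+)$, compatibly with the projections to $Y$. By \ref{degen}, we must show that the operator $\mathsf T=\sum_\beta Q^{\pi_*\beta}\,\mathsf T_\beta$ of $R$ is $\sW_{B,N}(Q^{[B]})$.

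Let $a_-$ and $a_+$ be monomials in the creation operators, applied to $\one$. By Proposition \ref{reduce} and Lemma \ref{local}, $(\mathsf Ta_-,a_+)$ is a sum over partitions $\lambda$, with weight $Q^{|\lambda|[B]}w_\lambda(B,N)$, and over partial matchings between the factors of $a_-$ and those of $a_+$. With the normalization \eqref{defstate}, a matched pair $\fq_k(\gamma)$, $\fq_k(\gamma')$ contributes $-k\int_S\gamma\gamma'$. An unmatched factor $\fq_k(\gamma)$ of $a_\pm$ contributes $\mp p_{\pm k}(\lambda)\int_B\gamma$. By the commutation relations in \ref{fock}, the sum over matchings is $(\Gamma_\lambda(B)a_-,a_+)$.
\end{proof}

\section{The Determinantal Quartic}\label{secDet}

\begin{say}\label{det}
Let $A(x)$ be a general $4\times4$ matrix of linear forms in $x_0,\dots,x_4$. We recall the classical geometry of $Y_0=\{\det A=0\}\subset\PP^4$. By Bertini's theorem, $A$ is transverse to the rank strata. So $Y_0$ is smooth except at finitely many points of corank two (there are twenty), and these are nodes. The threefold
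$$\widetilde Y=\{(x,a)\in\PP^4\times\PP^3 : A(x)a=0\}$$
is a small resolution of $Y_0$. Its exceptional curves $l_j$ have normal bundle $\cO(-1)^{\oplus2}$, and satisfy $H\cdot l_j=0$ and $H'\cdot l_j=1$.

Write $A(x)a=A'(a)x$. The $4\times5$ matrix $A'$ drops rank, by one, along a smooth determinantal curve $C\subset\PP^3$, which is connected. The second projection identifies $\widetilde Y$ with the blowup of $\PP^3$ along $C$. Since $x$ is given by the maximal minors of $A'$, the exceptional divisor has class $4H'-H$.

The divisor $\{x_0=0\}\subset\widetilde Y$ is the surface $S$ of the introduction. It misses the $l_j$, and it is the strict transform of a smooth quartic containing $C$. On $S$ we have $[C]=4H'-H$ and $H'\cdot C=10$. By Corollary \ref{P3} and Theorem \ref{blowup},
\begin{equation}\label{small}
\sum_\beta t^{H'\cdot\beta}v_\beta(\widetilde Y)=\sW_{4H'-H,\,4H'}(t^{10})\,v_{H'}(t).
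\end{equation}
\end{say}

\begin{say}
Choose a cubic form $G$ that vanishes at no node, and consider the family $\{\det A+\delta^2x_0G=0\}$ over the line with coordinate $\delta$. Its general member $Y$ is a smooth quartic threefold with hyperplane section $S$. We write $v_n(Y)$ for the state of degree $n$.
\end{say}

\begin{prop}\label{conifold}
There are a scalar series $\varphi(t)=1+O(t)$ and vectors $\hat v_{n,e}\in H^*(S^{[n]})\otimes\CC((u))$, with $\hat v_{0,0}=\one$, such that
$$\sum_\beta t^{H'\cdot\beta}v_\beta(\widetilde Y)=\varphi(t)\sum_{n\ge0}\sum_{e=0}^{3n}t^e\,\hat v_{n,e}
\qquad\text{and}\qquad v_n(Y)=\sum_{e=0}^{3n}\hat v_{n,e}.$$
\end{prop}

\begin{proof}
Let $\widehat Y$ be the blowup of $Y_0$ at its nodes, with exceptional divisors $E_j\cong\PP^1\times\PP^1$. It is also the blowup of $\widetilde Y$ along the $l_j$. Consider the invariants of $\widehat Y$ relative to $S$ and all the $E_j$, with no marking on any $E_j$. Define $\hat v_{n,e}$ from them by \eqref{defstate}, summing over the classes with $H\cdot\beta=n$, $H'\cdot\beta=e$ and $E_j\cdot\beta=0$. The only such effective class with $n=e=0$ is zero, so $\hat v_{0,0}=\one$.

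The entries of the adjugate of $A$ generate the ideal of the nodes. On $\widehat Y$ the adjugate factors as $a\cdot b^{\mathsf t}$, so the entries of $b$ generate the line bundle $3H-H'-\sum E_j$. This class and $H'$ are thus nef. Hence $\hat v_{n,e}=0$ unless $0\le e\le3n$.

Blowing up the singular points of the total space of the family degenerates $Y$ to $\widehat Y\cup\bigcup_jU_j$, where $U_j$ is a smooth quadric threefold with hyperplane section $E_j$. The degeneration of $\widetilde Y$ to the normal cone of the $l_j$ has the same form, with $U_j=\PP(\cO(-1)^{\oplus2}\oplus\cO)$ over $l_j$. In both cases the divisor $S$ is constant and misses the double locus, and $K_{U_j}=-3E_j$.

Relative maps to $(U_j,E_j)$ with $\ell$ markings of total contact order $k$ have virtual dimension $2k+\ell$. The insertions from $E_j$ have degree at most $2\ell$, which is smaller when $\ell>0$. So only terms with no marking on any $E_j$ occur in the two degeneration formulas.

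For the quadric this forces the curve in $U_j$ to be empty, which gives the second identity. For $\widetilde Y$, the curves in $U_j$ project to positive multiples of $l_j$. They contribute the factor $\varphi(t)$, which gives the first.
\end{proof}

\section{Applications to GW-Invariants}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_4$ be the equation of $Y$, and let $F_5$ be a general quintic form. Near $\delta=0$, the family $\{x_0F_4+\delta F_5=0\}$ is singular only along the smooth curve $B=S\cap\{F_5=0\}$ in its special fiber. Blowing up the component $\{x_0=\delta=0\}$ makes the total space smooth. The special fiber becomes the union, along $S$, of $Y$ and the blowup of $\PP^3$ along $B$.

Here $[B]=5H$ has degree $20$, and the normal class of $S$ in $\PP^3$ is $4H$. A curve of degree $n$ in $Y$ has intersection number $n$ with $S$. So \ref{degen}, Corollary \ref{P3} and Theorem \ref{blowup} give
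\begin{equation}\label{tyurin}
\exp\Bigl(\sum_{d\ge1,\,g\ge0}N_{g,d}\,u^{2g-2}Q^d\Bigr)
=\Bigl(\sW_{5H,4H}(Q^{20})\,v_H(Q),\ \sum_nQ^nv_n(Y)\Bigr).
\end{equation}

Let $\widehat Z(Q,t)$ be the right side, with $v_n(Y)$ replaced by $\sum_et^e\hat v_{n,e}$. By \eqref{small} and Proposition \ref{conifold}, $Z=\varphi(t)\widehat Z$, and $\widehat Z(Q,1)$ is the series \eqref{tyurin}. The coefficient of $Q^d$ in $\widehat Z$ is a polynomial in $t$ of degree at most $3d$, equal to $1$ for $d=0$. The same degree bound then holds for $\log\widehat Z$. For $d\ge1$, the coefficients of $Q^d$ in $\log Z$ and $\log\widehat Z$ agree. Setting $t=1$ gives \eqref{formula}.
\end{proof}

\begin{say}
We now make the integrals in \eqref{vL} explicit. Let $T=(\CC^*)^4$ act on $\PP^3$, and let $t_\alpha$ be the character of $\cO(-1)$ at the $\alpha$-th fixed point. The classes $V_j$, and hence $\EE_L$, lift to equivariant $K$-theory, with $T$ acting trivially on $S^{[4d]}$.

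By \cite{PT2}, the fixed components $F\subset P_m(\PP^3,d)$ are products of projective lines. They are indexed by a partition for each of the six coordinate lines and a box configuration at each of the four fixed points. The same paper computes the virtual tangent space on $F$, and the character $\chi_\alpha$ of the sections of the universal sheaf over the $\alpha$-th affine chart. The restrictions $V_j|_F$ are the solution of
$$\sum_{j=0}^3t_\alpha^j\,V_j|_F=1-\chi_\alpha\prod_{\alpha'\ne\alpha}(1-t_\alpha/t_{\alpha'}),\qquad\alpha=0,\dots,3.$$
By \cite{GP}, the integral in \eqref{vL} is the component in $H^{8d}(S^{[4d]})$ of
\begin{equation}\label{sum}
\sum_F\int_{[F]^{\vir}}\frac{c^T_{8d}(\EE_L)}{e^T(N_F^{\vir})}.
\end{equation}
Finally, Lehn \cite{Le} expresses multiplication by the Chern classes of $\cO_S(jL)^{[n]}$ through the operators $\fq_k$. So the surface $S$ enters only through its cohomology ring and the classes $H$ and $H'$.
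\end{say}

\begin{coro}\label{finite}
For each $d$, the Gopakumar-Vafa invariants $n_{g,d}$ of the quintic, for all $g$, are obtained from \eqref{formula} using finitely many of the sums \eqref{sum}, all of degree at most $3d$.
\end{coro}

\begin{proof}
Let $F_d(y)$ be the rational function \eqref{formula}. By the definition of $n_{g,d}$ and M\"obius inversion,
$$\sum_gn_{g,d}\bigl(-[1]^2\bigr)^{g-1}=\sum_{k|d}\frac{\mu(k)}kF_{d/k}(y^k).$$
The sum on the left is finite \cite{LiuR}, and its $g$-th term begins with $y^{1-g}$. So the $n_{g,d}$ are determined by the coefficients of $y^j$, $j\le1$, in the expansion at $y=0$. Each coefficient of $Q^dt^e$ in $Z$ is a finite sum over partitions and curve degrees. For each degree $d'$, the space $P_m(\PP^3,d')$ is empty when $m\ll0$. Hence only finitely many $m$ occur.
\end{proof}

The same state $v_H$ computes the double octic.

\begin{coro}
Let $X_8$ be a double cover of $\PP^3$ branched along a smooth octic. Then
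$$\exp\Bigl(\sum_{d\ge1,\,g\ge0}N_{g,d}(X_8)\,u^{2g-2}Q^d\Bigr)=\bigl(\sW_{8H,4H}(Q^{32})\,v_H(Q),\ v_H(Q)\bigr).$$
\end{coro}

\begin{proof}
Let $f$ be the equation of $S\subset\PP^3$, and $F_8$ a general octic form. Resolve the family $(w-f)(w+f)=\delta F_8$ as in the proof of Theorem \ref{main}. Its special fiber is the union, along $S$, of $\PP^3$ and the blowup of $\PP^3$ along a curve of class $8H$ and degree $32$. Now apply \ref{degen}, Corollary \ref{P3} and Theorem \ref{blowup}.
\end{proof}

\begin{rema}
The formula involves $S^{[12d]}$, and we do not claim that it is numerically efficient. We end with three checks, which are not used in the proofs.

In degree one, the leading term in $y$ comes from the Grassmannian $P_1(\PP^3,1)$, and $\Gamma_\emptyset$ produces classical secant numbers. The component $n=0$ gives the $1275$ quadrisecants of $B$. The component $n=1$ gives $B\cdot C=100$ for $e=0$. For $e=1$ it gives $B\cdot(80H'-17C)=700$, since the trisecant surface of $C$ has degree $80$ and multiplicity $17$ along $C$. Transposing $A$ exchanges $e$ and $3n-e$. The total is
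$$1275+100+700+700+100=2875.$$
For $X_8$ we get twice the number of quadrisecants of a curve of type $(4,8)$, which is the known value $2\cdot14752=29504$.

The sum over $\lambda$ cannot be omitted. If $B$ is a line on a quartic in $\PP^3$, the class of quadrisecants is not effective on the blowup, yet Cayley's quadrisecant formula gives $1$. So $\lambda=\emptyset$ contributes $-y+\cdots$. This is cancelled by the weight $w_\square=[1]^{-2}$.

Finally, if $B^2=N\cdot B=-2$, then $\bigl(\sW_{B,N-B}(z)\,x^{\mathsf n}\,\sW_{B,N}(z)\one,\one\bigr)$ reduces to the topological vertex formula \cite{AKMV} for local $\PP^1\times\PP^1$. This tests the sign of the exponent of $y$ in $w_\lambda$.
\end{rema}

\begin{thebibliography}{99}
\bibitem{AF} D. Abramovich and B. Fantechi, {\em Orbifold techniques in degeneration formulas.} Ann. Sc. Norm. Super. Pisa 16 (2016).
\bibitem{AKMV} M. Aganagic, A. Klemm, M. Mari\~no and C. Vafa, {\em The topological vertex.} Comm. Math. Phys. 254 (2005).
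\bibitem{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande and D. Zvonkine, {\em Gromov-Witten theory of complete intersections via nodal invariants.} arXiv:2109.13323.
\bibitem{Bo} P. Bousseau, {\em The quantum tropical vertex.} Geom. Topol. 24 (2020).
\bibitem{BP} J. Bryan and R. Pandharipande, {\em The local Gromov-Witten theory of curves.} J. Amer. Math. Soc. 21 (2008).
\bibitem{CGL} H.-L. Chang, S. Guo and J. Li, {\em Polynomial structure of Gromov-Witten potential of quintic 3-folds.} Ann. of Math. 194 (2021).
\bibitem{CGYZ} H.-L. Chang, S. Guo, L. You and H. Zhang, {\em Conifold gap for the quintic threefold.} arXiv:2609.13921.
\bibitem{CMMP} A. Cobos Rabano, E. Mann, C. Manolache and R. Picciotto, {\em Higher genus reduced Gromov-Witten invariants via desingularizations of sheaves.} arXiv:2310.06727.
\bibitem{DT} S. Donaldson and R. Thomas, {\em Gauge theory in higher dimensions.} The Geometric Universe, Oxford Univ. Press, 1998.
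\bibitem{FL} H. Fan and Y.-P. Lee, {\em Towards a quantum Lefschetz hyperplane theorem in all genera.} Geom. Topol. 23 (2019).
\bibitem{GP} T. Graber and R. Pandharipande, {\em Localization of virtual classes.} Invent. Math. 135 (1999).
\bibitem{GV} T. Graber and R. Vakil, {\em Relative virtual localization and vanishing of tautological classes on moduli spaces of curves.} Duke Math. J. 130 (2005).
\bibitem{GJR} S. Guo, F. Janda and Y. Ruan, {\em Structure of higher genus Gromov-Witten invariants of quintic 3-folds.} arXiv:1812.11908.
\bibitem{He} M. Hecht, {\em The topological string on the quintic to genus 83 and the rank-two D4-D2-D0 indices.} arXiv:2610.38473.
\bibitem{HL} Y. Hu and J. Li, {\em Derived resolution property for stacks, Euler classes and applications.} Math. Res. Lett. 18 (2011).
\bibitem{KL} Y.-H. Kiem and J. Li, {\em Localizing virtual cycles by cosections.} J. Amer. Math. Soc. 26 (2013).
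\bibitem{Ko} M. Kontsevich, {\em Enumeration of rational curves via torus actions.} The Moduli Space of Curves, Progr. Math. 129, 1995.
\bibitem{Le} M. Lehn, {\em Chern classes of tautological sheaves on Hilbert schemes of points on surfaces.} Invent. Math. 136 (1999).
\bibitem{LR} A.-M. Li and Y. Ruan, {\em Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds.} Invent. Math. 145 (2001).
\bibitem{Li} J. Li, {\em A degeneration formula of GW-invariants.} J. Differential Geom. 60 (2002).
\bibitem{LW} J. Li and B. Wu, {\em Good degeneration of Quot-schemes and coherent systems.} Comm. Anal. Geom. 23 (2015).
\bibitem{LZ} J. Li and A. Zinger, {\em On the genus-one Gromov-Witten invariants of complete intersections.} J. Differential Geom. 82 (2009).
\bibitem{LiuR} Z. Liu and Y. Ruan, {\em Castelnuovo bound and higher genus Gromov-Witten invariants of quintic 3-folds.} arXiv:2210.13411.
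\bibitem{Ma} E. Markman, {\em Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces.} J. Reine Angew. Math. 544 (2002).
\bibitem{MNOP} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, {\em Gromov-Witten theory and Donaldson-Thomas theory, II.} Compos. Math. 142 (2006).
\bibitem{MP} D. Maulik and R. Pandharipande, {\em A topological view of Gromov-Witten theory.} Topology 45 (2006).
\bibitem{MPT} D. Maulik, R. Pandharipande and R. Thomas, {\em Curves on K3 surfaces and modular forms.} J. Topol. 3 (2010).
\bibitem{Na} H. Nakajima, {\em Heisenberg algebra and Hilbert schemes of points on projective surfaces.} Ann. of Math. 145 (1997).
\bibitem{Ne} D. Nesterov, {\em Quasimaps to moduli spaces of sheaves on a K3 surface.} Forum Math. Sigma 12 (2024).
\bibitem{OP} A. Okounkov and R. Pandharipande, {\em Gromov-Witten theory, Hurwitz theory, and completed cycles.} Ann. of Math. 163 (2006).
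\bibitem{PP1} R. Pandharipande and A. Pixton, {\em Gromov-Witten/Pairs descendent correspondence for toric 3-folds.} Geom. Topol. 18 (2014).
\bibitem{PP2} R. Pandharipande and A. Pixton, {\em Gromov-Witten/Pairs correspondence for the quintic 3-fold.} J. Amer. Math. Soc. 30 (2017).
\bibitem{PT1} R. Pandharipande and R. Thomas, {\em Curve counting via stable pairs in the derived category.} Invent. Math. 178 (2009).
\bibitem{PT2} R. Pandharipande and R. Thomas, {\em The 3-fold vertex via stable pairs.} Geom. Topol. 13 (2009).
\end{thebibliography}

\end{document}
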